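\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\newcommand{\M}{\mathcal M}
\newcommand{\Sph}{\mathcal S}
\newcommand{\F}{\mathcal F}
\newcommand{\Ent}{\mathcal H}
\newcommand{\Sc}{\mathcal R}
\newcommand{\R}{\mathbb R}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\ep}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\na}{\nabla}
\newcommand{\av}[1]{\bigl[#1\bigr]}

\title{Almost Extremal Conformal Classes on\\ Connected Sums of Spherical Space Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $N=\Sph^3/\Gamma$ be a spherical space form with $|\Gamma|\ge3$, and $Y_N$ the Yamabe constant of its round metric. Schoen's conjecture, proved in 2026, says that no conformal class on $N$ has a larger Yamabe constant. We describe the conformal classes which nearly attain $Y_N$, on $N$ and on every connected sum $N\#M'$.

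If the Yamabe constant is at least $Y_N-\de$, then some metric in the class agrees with the round metric, and its Levi-Civita connection with the round connection, up to $L^2$ errors of size $C\sqrt\de$. The constant depends only on $N$, and the exponent is optimal.

We deduce a converse to Joyce's gluing theorem. If there are $k$ spherical summands with groups of order $|\Gamma|$, then every almost extremal class contains $2^k-1$ metrics of scalar curvature $6$. Their volumes and spectra approach those of the disjoint unions of the round summands.

\medskip\noindent{\bf 2020 MSc classifications:} primary 53C18, secondary 53C21, 53E20.
\end{abstract}

\section{Introduction}

Let $M$ be a closed oriented $3$-manifold, one of whose prime summands is a spherical space form $N=\Sph^3/\Gamma$ with $q=|\Gamma|\ge3$. The round metric $g_N$ of curvature $1$ has volume and Yamabe constant
\[
V=2\pi^2/q,\qquad Y_N=6V^{2/3}.
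\]
Suppose the other summands have Yamabe invariant at least $Y_N$. Joining them to $(N,g_N)$ by thin necks gives conformal classes on $M$ whose Yamabe constants approach $Y_N$, by Kobayashi \cite{Kob}. Joyce \cite{Joy} found constant scalar curvature metrics in glued classes of this kind. On the sum of two nondegenerate pieces of positive scalar curvature there are three. Two resemble a single piece, with the other crushed by the conformal factor, and the third resembles both pieces together.

In this paper we reverse the construction. We start from an arbitrary conformal class $c$ on $M$ with Yamabe constant $Y(c)\ge Y_N-\de$, and recover the round pieces from it. We assume no bound on curvature, diameter or isoperimetric constants, and nothing about the other summands. Our main result, Theorem \ref{main}, gives a metric $g\in c$, a map $f:M\to N$ and a bundle isometry $\Phi:TM\to f^*TN$ with
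\begin{equation}\label{intro}
\int_M\bigl(|df-\Phi|^2+|\na\Phi|^2\bigr)\,dV_g+|\vol(g)-V|\le C\de,
\end{equation}
where $C$ depends only on $N$. The first term compares the two metrics and the second compares their connections. So \eqref{intro} is an estimate of $H^1$ type for the metric, like the second variation of the total scalar curvature, but it holds over all conformal classes. The power of $\de$ cannot be improved (Proposition \ref{optimal}).

Our second result, Theorem \ref{multi}, concerns a manifold with summands $N_1,\dots,N_k$ whose groups all have order $q$. For each nonempty set of these summands, an almost extremal class contains a metric of scalar curvature $6$ whose volume and spectrum are close to those of their disjoint union. When $k=2$ this is Joyce's pattern of three metrics. Thus the pattern is forced by the value of the Yamabe constant alone, and the Yamabe minimax procedure finds the Einstein metric of every summand of largest order.

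Our method is to run Ricci flow through singularities until the summand $N$ is round, and to carry its volume measure and its Killing spinors back to time zero. Perelman's entropy measures what is lost on the way. The entropy is not conformally invariant, and we use Brouwer's theorem to find a starting metric in $c$ for which the loss is bounded by the Yamabe deficit.

Much earlier work concerns the extremal value itself. Schoen \cite{Sch} conjectured that the round metric realizes the Yamabe invariant of a spherical space form. Bray and Neves \cite{BN} proved this for $\RP^3$, and Akutagawa and Neves \cite{AN} treated its connected sums. In 2026 Mazurowski, Wang, Yao and Zhou \cite{MWYZ} presented a proof for lens spaces, with rigidity, and Loren \cite{Lor} independently gave the sharp bound for three-dimensional spherical space forms. Both use Poincar\'e--Einstein fillings. The inequality $Y(c)\le Y_N$ reappears in \S\ref{s23} by another route, because we need its remainder terms.

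Less is known about stability. Mazurowski and Yao \cite{MY} prove a qualitative result for $\Sph^3$, in the $d_p$ sense after stereographic projection. Mondal and Yau \cite{MoY} use singular Ricci flow to study volume stability of hyperbolic $3$-manifolds. Engelstein, Neumayer and Spolaor \cite{ENS} prove quantitative stability of Yamabe minimizers inside one fixed conformal class. We know of no previous stability theorem for the Yamabe invariant of a space form with $q\ge3$. Our constants come partly from compactness and are not explicit, and we prove nothing when $q\le2$.

The rest of this section fixes notation and quotes the facts we need about Ricci flow. In \S\ref{s2} we choose the starting metric. In \S\ref{s3} we construct the spinors and prove \eqref{intro}, and in \S\ref{s4} we produce the constant scalar curvature metrics. The linear analysis on singular Ricci flows is collected in the appendix.

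\subsection{Analytic preliminaries}

We write $\Delta=\operatorname{tr}\na^2$, and $R$ for scalar curvature. Volume forms are usually omitted, and $\|\cdot\|_p$ is the $L^p$ norm. Constants $C$ and $O(\cdot)$ depend only on $N$. Constants $C_g$ may depend on the metric $g$ too. The symbol $*$ denotes a contraction with parallel tensors whose coefficients are bounded functions of time. Recall that two metrics of curvature $1$ on $N$ are isometric, by de Rham's theorem.

\subsection{The Yamabe problem}

For a metric $g$ on $M$ put
\[
E_g(u)=\int_M\bigl(8|\na u|^2+Ru^2\bigr),\qquad Q(g)=\vol(g)^{-1/3}\int_MR .
\]
Then $E_{w^4g}(u)=E_g(wu)$ and $Q(u^4g)=E_g(u)/\|u\|_6^2$. The {\it Yamabe constant} $Y(c)$ is the infimum of $Q$ over the conformal class $c$; see \cite{LP}. For the round sphere it is $Y_{\Sph}=6(2\pi^2)^{2/3}$. As $3^{2/3}>2$, we have
\begin{equation}\label{half}
Y_N<\tfrac12Y_{\Sph}.
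\end{equation}
On $(N,g_N)$ the only minimizers are the constants, by Obata \cite{Oba}. No nonzero linear function is $\Gamma$-invariant, so the first positive eigenvalue of $-\Delta$ on $N$ is at least $8$.

Suppose $\phi_j\rightharpoonup\phi$ in $H^1(M,g)$, with $\|\phi_j\|_6=1$ and $\|\phi\|_6^6=1-m$. The sharp Sobolev inequality \cite[\S2]{LP} and the Brezis--Lieb lemma \cite{BL} give
\begin{equation}\label{conc}
\liminf E_g(\phi_j)\ge Y([g])\,(1-m)^{1/3}+Y_{\Sph}\,m^{1/3}.
\end{equation}

\subsection{Singular Ricci flows}

The following is due to Kleiner and Lott \cite[\S1]{KL2} and Bamler and Kleiner \cite[\S1]{BK1}, \cite[\S2]{BK2}.

\begin{thm}\label{srf}
A metric $g$ on $M$ with $R>0$ has a unique singular Ricci flow. This is a $4$-manifold $\M$ with a time function $t$, a time vector field $\partial_t$, and metrics $g_t$ on the slices $\M_t$. It is locally an ordinary Ricci flow, has boundary $\M_0=(M,g)$, and has these properties.
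\begin{itemize}
\item[(i)] We have $R\ge\min R_g$, and $\M_t$ is empty for large $t$. The function $R$ is proper and integrable on $\M$, and each slice has finite volume.
\item[(ii)] For each $\ep>0$, points of large enough curvature are $\ep$-close after rescaling to points of $\kappa$-solutions. The threshold is uniform for $g$ in a $C^\infty$-compact set. Each point has a two-sided parabolic neighbourhood of radius $C_g^{-1}R^{-1/2}$, cut off at $t=0$, on which $|\na^l\Rm|\le C_{g,l}R^{1+l/2}$.
\item[(iii)] $\M$ is the limit of Perelman's flows with surgery from $g$, as the surgery scale tends to zero. It is also the limit of the singular flows from $g_i$, if $g_i\to g$ smoothly. Here convergence is smooth on compact sets, through time-preserving diffeomorphisms that are the identity on $M$, and whose domains and images eventually contain any given sublevel set of $R$.
\item[(iv)] In a component of a slice, all but finitely many points flow back to $M$ along $-\partial_t$.
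\end{itemize}
\end{thm}

We also need a backward curvature estimate. For flows with surgery it is Perelman's \cite[Cor.~6.8]{Per2}, \cite[\S88]{KL1}, combined with Hamilton--Ivey pinching. It is scale invariant, and passes to $\M$ by (iii).

\begin{prop}\label{back}
For each $v>0$ there are $\bar r,b,K>0$ with the following property. Suppose a ball $B_r(x)$ in a compact component of $\M_t$ has $r\le\bar r\sqrt t$, sectional curvature at least $-r^{-2}$, and volume at least $vr^3$. Then $B_{r/8}(x)$ flows back to time $t-br^2$, and $|\Rm|\le Kr^{-2}$ along the way.
\end{prop}

We write $\Box=\partial_t-\Delta$ and $\Box^*=-\partial_t-\Delta+R$.

\section{Choosing a metric in the conformal class}\label{s2}

In this section we attach to each metric of positive scalar curvature a probability density $H$, which records where the summand $N$ sits. We then choose the metric so that it fits its own density.

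\subsection{Following a summand along the flow}

A {\it round end} of $\M$ is a maximal family of compact components $N_t\subset\M_t$ of positive sectional curvature, related by the flow of $\partial_t$. By Hamilton \cite{Ham1} it shrinks to a round point, and $\min_{N_t}R$ increases strictly to infinity. Theorem \ref{srf}(iv) gives a homomorphism $\pi_1(N_t)\to\pi_1(M)$, up to conjugacy. We say the end {\it belongs to $N$} if $N_t$ is diffeomorphic to $N$ and this homomorphism is an isomorphism onto the free factor $\Gamma$. The next lemma adapts the description of the flow of a space form in \cite{BK2}.

\begin{lem}\label{end}
{\rm(a)} Exactly one round end belongs to $N$.

{\rm(b)} Let $g$ range over a compact set of metrics with $R>0$. For all large $\Lambda$ there is a unique time $t_1(g)$ at which $\min R=\Lambda$ on this end, and $t_1$ is continuous. As $\Lambda\to\infty$, the rescaled slices $N_{t_1}$ converge smoothly to $(N,g_N)$, uniformly in $g$.

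{\rm(c)} Finite principal coverings and spin structures of $M$ extend over $\M$.
\end{lem}

\begin{proof}
Consider a flow with surgery from $g$. It becomes extinct. Let $r$ be a canonical neighbourhood scale valid for its whole lifetime, with $r^{-2}>\max R_g$. We may take $r$ independent of the surgery scale, and uniform in $g$.

A closed component covered by canonical neighbourhoods is either almost round, or one of $\Sph^3$, $\RP^3$, $\RP^3\#\RP^3$ and $\Sph^1\times\Sph^2$. By the topological description of surgery \cite[\S\S67, 73]{KL1}, the summand $N$ is therefore discarded exactly once, as an almost round component. Follow this component backwards. While $\min R\ge r^{-2}$ it is almost round, so it contains no surgery cap and continues smoothly to earlier times. Hence we reach an almost round slice with $\min R=r^{-2}$.

These slices have bounded curvature. By Theorem \ref{srf}(iii) they subconverge to a slice of a round end of $\M$. The homomorphism to $\pi_1(M)$ survives in the limit, since a generic loop sweeps out a compact annulus on its way back to $M$. So this end belongs to $N$. Conversely, take a late slice of any end belonging to $N$. It is approximated by almost round components carrying the summand $N$, and these are later slices of the component just followed. This proves (a).

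The end contains a slice with $\min R=r^{-2}$, so $t_1$ exists for $\Lambda>r^{-2}$. It is continuous by (a) and Theorem \ref{srf}(iii). The uniform convergence follows from Theorem \ref{srf}(ii) and the list above.

For (c), coverings and spin structures extend through each surgery, as the surgery spheres and caps are simply connected. So they extend over every compact submanifold of $\M$. There are finitely many extensions on each, and a diagonal argument finishes the proof.
\end{proof}

\subsection{Three identities}

Given $t_1$, let $\bar R$ be the mean scalar curvature of $N_{t_1}$, and put
\[
T=t_1+\frac3{2\bar R},\qquad\tau=T-t,\qquad Q_1=Q(N_{t_1}).
\]
The next result is proved in the appendix. On smooth closed flows the formulas are standard, and the one for $\F$ is Perelman's \cite{Per1}.

\begin{prop}\label{heat}
There is a unique $H\ge0$ on $\M_{[0,t_1]}$ with $\Box^*H=0$ and $RH$ bounded, which equals $1/\vol(N_{t_1})$ on $N_{t_1}$ and vanishes on the rest of $\M_{t_1}$. Its restriction to $M$ is positive, and depends continuously on $g$ in Lemma \ref{end}(b). Write $H=e^{-h}$ where $H>0$, and define
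\[
\Ent=\int_{\M_t}H\log H,\qquad\Sc=\int_{\M_t}RH,\qquad\F=\int_{\M_t}(R+|\na h|^2)H .
\]
Then $\int H=1$, $\int(R+\Delta h)H=\F$, and
\[
\Ent'=\F,\qquad\Sc'=2\int|\Ric|^2H,\qquad\F'=2\int|\Ric+\na^2h|^2H .
\]
\end{prop}

Define the tensors
\[
P=\Ric-\frac{g_t}{2\tau},\qquad S=P+\na^2h .
\]
At time $0$ put $u=\sqrt H$ and $\theta=\frac23T\F$. Below, $\iint$ means $\int_0^{t_1}dt\int_{\M_t}$, and all other quantities are evaluated at time $0$.

\begin{cor}\label{ident}
We have
\begin{gather}
\log\frac{Q_1\|u\|_6^2}{\F}=(\theta-1-\log\theta)+\bigl(\log\|u\|_6^2-\tfrac23\Ent\bigr)+\tfrac43\iint\tau|S|^2H,\label{id1}\\
\tfrac32T(1-\theta)=2\iint\tau^2|S|^2H,\label{id2}\\
\tfrac32T(1-\theta)+4T^2\|\na u\|_2^2=2\iint\tau^2|P|^2H.\label{id3}
\end{gather}
The three terms on the right of \eqref{id1} are nonnegative.
\end{cor}

\begin{proof}
Expanding the squares and using Proposition \ref{heat} gives
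\begin{gather*}
\bigl(\tau\F-\Ent-\tfrac32\log\tau\bigr)'=2\tau\int|S|^2H,\\
\bigl(\tau^2\F-\tfrac32\tau\bigr)'=2\tau^2\int|S|^2H,\qquad
\bigl(\tau^2\Sc-\tfrac32\tau\bigr)'=2\tau^2\int|P|^2H .
\end{gather*}
At $t_1$ we have $\F=\Sc=3/(2\tau)$ and $\Ent=-\log\vol(N_{t_1})$. Integrate from $0$ to $t_1$, and use $\F-\Sc=4\|\na u\|_2^2$ at time $0$. The second term in \eqref{id1} is nonnegative by Jensen's inequality, since $\|u\|_6^6=\int H^2\cdot H$.
\end{proof}

\subsection{A fixed point argument}\label{s23}

At time $0$ we have $2\F=E_g(u)+\int Ru^2$. The first summand is at least $Y(c)\|u\|_6^2$, for every $g\in c$. The second would obey the same bound if $R$ were proportional to $u^4$. As $u$ depends on $g$ through the whole flow, this is a fixed point problem, and we solve it approximately.

\begin{prop}\label{choice}
Every conformal class $c$ on $M$ has $Y(c)\le Y_N$. Suppose $Y(c)\ge Y_N-\de$, with $\de>0$ small. Then there are $g\in c$ with $R>0$, and a choice of $t_1$, such that $T=\frac14$, $t_1\ge\frac3{16}$, and $\tau|P|\le\frac1{100}$ on $N_{t_1}$. Moreover, the function $Z=VH$ on $M$ satisfies $\int Z=V$ and
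\begin{gather}
\int Z^3=V+O(\de),\qquad\int RZ=6V+O(\de),\qquad\|R\|_{3/2}\le Y_N+C\de,\label{c1}\\
\int\bigl(|\na\sqrt Z|^2+Z(Z-1)^2\bigr)\le C\de,\label{c2}\\
\iint\bigl(\tau|S|^2+\tau^2|P|^2\bigr)H\le C\de.\label{c3}
\end{gather}
\end{prop}

\begin{proof}
We may assume $Y=Y(c)>0$. Fix $g_0\in c$. Choose smooth positive functions $W_1,W_2,\dots$ of $L^{3/2}(g_0)$ norm $1$, dense among the nonnegative functions of norm $1$. For a probability vector $s\in\R^j$ put $W_s=\sum s_iW_i$. Let $\lambda_s$ and $w_s>0$ be the first eigenvalue and normalized eigenfunction of
\[
(-8\Delta_{g_0}+R_{g_0})w=\lambda W_sw .
\]
H\"older's inequality gives $\lambda_s\ge Y$. The metrics $g_s=w_s^4g_0$ form a compact family. They have $R=\lambda_sW_sw_s^{-4}>0$ and $\|R\|_{3/2}\le\lambda_s$.

Choose $\Lambda$ so large that for all $s$ we have $Q_1\le Y_N+1/j$, $t_1\ge\frac34T$, and $\tau|P|\le\frac1{100}$ on $N_{t_1}$. Let $u_s$ be the function $u$ of $g_s$, and put $\phi_s=u_sw_s/\|u_sw_s\|_{L^6(g_0)}$. Define
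\[
\alpha=\frac{E_{g_s}(u_s)}{\|u_s\|_6^2}=E_{g_0}(\phi_s),\qquad
\beta=\frac{\int Ru_s^2\,dV_{g_s}}{\|u_s\|_6^2}=\lambda_s\int W_s\phi_s^2\,dV_{g_0},
\]
where $\|u_s\|_6$ uses $g_s$. By \eqref{id1},
\begin{equation}\label{ab}
\alpha+\beta=2\F/\|u_s\|_6^2\le2Q_1\le2Y_N+2/j .
\end{equation}

The functions $p_i(s)=\int W_i\phi_s^2\,dV_{g_0}$ are continuous, by Proposition \ref{heat}. Put $\bar p=\sum s_ip_i$. By Brouwer's theorem, Nash's map
\[
s_i\longmapsto\frac{s_i+(p_i-\bar p)_+}{1+\sum_l(p_l-\bar p)_+}
\]
has a fixed point $s(j)$. Some $i$ with $s_i>0$ has $p_i\le\bar p$, so the denominator equals $1$ there. Hence $\bar p=\max_{i\le j}p_i$ at $s(j)$.

Now let $j\to\infty$. By \eqref{ab} the $\phi_{s(j)}$ are bounded in $H^1$, so a subsequence converges weakly to some $\phi$. Write $\|\phi\|_6^6=1-x^3$ with $x\in[0,1]$. Then $\|\phi\|_6^2\ge1-x$. Density of the $W_i$, and \eqref{conc}, give
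\[
\liminf\bar p\ge\|\phi\|_6^2\ge1-x,\qquad\liminf\alpha\ge Y(1-x)+Y_{\Sph}\,x .
\]
Since $\beta\ge Y\bar p$, inequality \eqref{ab} yields
\[
Y(1-x)+\tfrac12Y_{\Sph}\,x\le Y_N .
\]
By \eqref{half} this forces $Y\le Y_N$, and $x\le C\de$ if $Y\ge Y_N-\de$.

Fix a large $j$ in the subsequence, and let $g=g_{s(j)}$. Then $\alpha\ge Y$, $\lambda_s\ge Y$ and $\bar p\ge1-C\de$. Together with \eqref{ab}, this shows that $\alpha$, $\beta$, $\lambda_s$ and $Q_1$ all equal $Y_N+O(\de)$. So each term on the right of \eqref{id1} is $O(\de)$, and then $\theta=1+O(\de)$ by \eqref{id2}.

Rescale so that $T=\frac14$. Then $\F=6+O(\de)$, and therefore
\[
\|u\|_6^2=V^{-2/3}+O(\de),\qquad 8\|\na u\|_2^2=(\alpha-\beta)\|u\|_6^2=O(\de),
\]
and $\Ent=-\log V+O(\de)$. This gives \eqref{c1} and the first half of \eqref{c2}. With \eqref{id3} it gives \eqref{c3}. Finally $\int Z\log Z=O(\de)$, and $(Z-1)^2\le Z^2-1-2\log Z$, which gives the rest of \eqref{c2}.
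\end{proof}

\subsection{The flow at positive times}

From now on $g$ is the metric of Proposition \ref{choice}. It may have large curvature, and its flow may have many singularities. We show that these do not touch the summand $N$ after a short time.

\begin{lem}\label{round}
Let $t_*\in(0,\frac18]$, $l\in\mathbb N$ and $\ep>0$. If $\de$ is small enough, depending only on these and $N$, then the round end is defined on $[t_*,t_1]$, and it supports $H$ there. For $t\in[t_*,\frac18]$ the metric $g_t/4\tau$ on $N_t$ is $\ep$-close to $g_N$ in $C^l$ up to diffeomorphism, and $|H\vol(N_t)-1|\le\ep$.
\end{lem}

\begin{proof}
Call $t\in[t_*,t_1]$ {\it good} if the end is defined and has $\tau|P|\le\frac1{100}$ on $[t,t_1]$. Then $t_1$ is good. At a good time the metric $g_t/4\tau$ has curvature between $\frac12$ and $\frac32$. Klingenberg's estimate on the universal cover bounds the volumes of its balls below, in terms of $q$.

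Apply Proposition \ref{back} at every point of $N_t$, with $r$ a small multiple of $\sqrt\tau$. We find $b,K>0$, depending only on $t_*$ and $N$, such that $N_t$ flows back to time $t-b\tau(t)\ge0$ as a compact component with $|\Rm|\le K/\tau(t)$. By uniqueness $H$ vanishes off this component, and so has mass $1$ on it.

Take any sequence of such situations with $\de\to0$, and rescale so that $\tau(t)=1$. By Shi's estimates and Hamilton's compactness theorem, a subsequence converges smoothly on $(t-b,t]$ to a Ricci flow on $N$. The densities $H$ converge smoothly on $(t-b,t)$ to a positive solution of mass $1$. The bound on $S$ in \eqref{c3} is scale invariant, so $S=0$ in the limit. A closed three-dimensional shrinking soliton has constant curvature, by Ivey \cite{Ivey}. Thus $h$ is spatially constant and $P=0$ in the limit, on $(t-b,t]$ by continuity.

So for small $\de$, if $t$ is good then so is $\max(t_*,t-\frac12b\tau(t))$. Hence $t_*$ is good. Each time in $[t_*,\frac18]$ lies in the middle of one of the intervals just considered, and the same limit gives the remaining assertions.
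\end{proof}

\section{The stability theorem}\label{s3}

We now carry Killing spinors from the nearly round slice back to $M$. Two features make this work. The maximum principle keeps the spinors bounded, and in dimension three the tensor $P$ controls the whole curvature.

\subsection{Almost parallel sections}

Extend a spin structure of $M$ over $\M$ by Lemma \ref{end}(c). The spinor bundle of the slices is a right quaternionic line bundle. It has a metric connection on $\M$, which is the Levi-Civita connection along the slices, and in the time direction is induced by Uhlenbeck's rule $\na_tX=[\partial_t,X]-\Ric(X)$. Define
\[
D^\pm_X=\na_X\pm\tfrac12\kappa\,X\cdot\,,\qquad D^\pm_t=\na_t,\qquad\kappa=(4\tau)^{-1/2},
\]
where $X\cdot$ is Clifford multiplication. Note that $\kappa=1$ at time $0$.

The spatial curvature of $D^\pm$ is linear in the difference between $\Rm$ and the curvature tensor of constant curvature $\kappa^2$. As $2\kappa^2=1/2\tau$, it is linear in $P$. The mixed curvature is that of $\na$, which is linear in $\na\Ric=\na P$, plus the term
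\[
\pm\tfrac12\bigl(\kappa'X-\kappa\Ric(X)\bigr)\cdot=\mp\tfrac12\kappa P(X)\cdot .
\]
So for $t\le\frac18$ the curvature $\Omega$ satisfies
\begin{equation}\label{curv}
\Omega(X,Y)=P*X*Y,\qquad\Omega(\partial_t,X)=\na P*X+P*X .
\end{equation}
This remains true after twisting by a flat bundle, and it is trivially true for a flat bundle itself.

\begin{prop}\label{transport}
Let $D$ be one of these connections, and $t_*\in[\frac1{16},\frac18]$. For each unit section $\psi_*$ over $N_{t_*}$ there is a smooth section $\psi$ over $M$ with $|\psi|\le1$ and
\[
\int_M\bigl(|D\psi|^2+1-|\psi|^2\bigr)Z\le C\de+C\int_{N_{t_*}}|D\psi_*|^2H .
\]
\end{prop}

\begin{proof}
By Lemma \ref{linear} there is a solution of $-D_t\Psi=\Delta\Psi-R\Psi$ on $\M_{[0,t_*]}$ with final value $H\psi_*$ and $|\Psi|\le H$. Where $H>0$, put $\psi=\Psi/H$, and let $B=D\psi$ be its spatial derivative. Write
\[
\mathcal L=-D_t-\Delta+2D_{\na h}.
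\]
Then $\mathcal L\psi=0$, and $\Box^*(pH)=H\mathcal Lp$ for functions $p$.

Commute a derivative past $\mathcal L$. The time derivative and the Laplacian each contribute $-\Ric(B)$, and the drift contributes $-2\na^2h(B)$. With \eqref{curv} this gives
\begin{equation}\label{LB}
\mathcal LB=-\tau^{-1}B-2S(B)+P*B+(\na P+P+P*\na h)*\psi .
\end{equation}

Let $\eta$ be the cut-off function of \S\ref{A2}, which equals $1$ where $R\le K$. Write
\[
\av p=\int_{\M_t}\eta^4pH,\qquad e(t)=\int_{\M_t\cap\{R\ge K\}}R^2H .
\]
Then $\int e\,dt\to0$ as $K\to\infty$. We have $|\na\eta|^2+|\Box\eta|\le C_gR$, and these derivatives vanish where $R<K$.

Now $\mathcal L|B|^2=2\langle\mathcal LB,B\rangle-2|DB|^2$. Integrate this against $\eta^4H$, and move the derivative off $\na P$ by parts. Since $|\psi|\le1$, the terms without a good sign are bounded by a constant times
\[
(|S|+|P|)|B|^2+|P|\bigl(|DB|+|B|+|B||\na h|\bigr),
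\]
apart from those containing derivatives of $\eta$. We absorb $|P||B|$ using the term $-\tau^{-1}B$ in \eqref{LB}. For any $\ep>0$, Young's inequality then gives
\begin{equation}\label{dB}
-\frac d{dt}\av{|B|^2}\le-\av{|DB|^2}+\ep\av{|B|^4}+C_\ep\av{|S|^2+|P|^2+|\na h|^4}+C_{\ep,g}\,e .
\end{equation}

It remains to bound the quartic terms. Write $|B|^4=|B|^2\langle B,D\psi\rangle$ and $|\na h|^4H=-|\na h|^2\langle\na h,\na H\rangle$, and integrate by parts. This gives
\begin{align*}
\av{|B|^4}&\le C\av{|B|^2|DB|+|B|^3|\na h|}+C\int\eta^3|\na\eta||B|^3H,\\
\av{|\na h|^4}&\le C\av{|\na h|^2|\na^2h|}+C\int\eta^3|\na\eta||\na h|^3H .
\end{align*}
As $\na^2h=S-P$, another use of Young's inequality shows that
\[
\av{|B|^4}\le C\av{|DB|^2+|\na h|^4}+C_ge,\qquad
\av{|\na h|^4}\le C\av{|S|^2+|P|^2}+C_ge .
\]
Choosing $\ep$ small in \eqref{dB}, we obtain
\[
-\frac d{dt}\av{|B|^2}\le C\av{|S|^2+|P|^2}+C_ge .
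\]
By \S\ref{A2} we may integrate this in time, across the zero set of $H$. Letting $K\to\infty$ and using \eqref{c3}, we get for all $t\le t_*$
\[
\int_{\M_t}|B|^2H\le\int_{N_{t_*}}|D\psi_*|^2H+C\de .
\]
Finally $\Box^*(|\psi|^2H)=-2|B|^2H$, and $|\psi|^2H$ is bounded. So \eqref{parts} gives
\[
\int_M(1-|\psi|^2)H=2\int_0^{t_*}\!\!\int_{\M_t}|B|^2H,
\]
which completes the proof.
\end{proof}

\subsection{The main estimate}

\begin{thm}\label{main}
Let $N=\Sph^3/\Gamma$ with $|\Gamma|\ge3$. There are $\de_0,C>0$, depending only on $N$, with the following property. Let $M'$ be any closed oriented $3$-manifold, and $c$ a conformal class on $M=N\#M'$ with $Y(c)\ge Y_N-\de$, where $0<\de\le\de_0$. Then there exist a metric $\tilde g\in c$, a smooth map $f:M\to N$ which is onto on fundamental groups, and a bundle isometry $\Phi:(TM,\tilde g)\to f^*(TN,g_N)$, such that
\[
\int_M\bigl(|df-\Phi|^2+|\na\Phi|^2\bigr)\,dV_{\tilde g}+|\vol(\tilde g)-V|+|Q(\tilde g)-Y_N|\le C\de .
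\]
Here $\na\Phi$ is defined by the Levi-Civita connections of $\tilde g$ and $g_N$.
\end{thm}

\begin{proof}
Take $g$ from Proposition \ref{choice}. By \eqref{c3} there is $t_*\in[\frac1{16},\frac18]$ with $\int_{N_{t_*}}|P|^2H\le C\de$. By Lemma \ref{round} we may identify $N_{t_*}$ with $N$, so that $g_{t_*}/4\tau$ is as close to $g_N$ as we like in $C^l$, and $H$ is nearly constant. Extend over $\M$ the covering of $M$ given by the projection $\pi_1(M)\to\Gamma$. It restricts to the universal covering of $N_{t_*}$.

{\it Step 1: the spinors.} On the unit sphere the connections $\na_X\pm\frac12X\cdot$ are flat. Let $\xi_\pm$ be parallel unit spinors for them. The spin structure of $N_{t_*}$ makes $\Gamma$ act on spinor fields over $\Sph^3$, and $\gamma\cdot\xi_\pm=\xi_\pm\rho_\pm(\gamma)$ for homomorphisms $\rho_\pm:\Gamma\to Sp(1)$. Spinor fields on the covering of $\M$ which obey this rule are the sections of a bundle $\mathbb S_\pm\to\M$ of real rank $4$. It carries the connection $D^\pm$.

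On $N_{t_*}$ the connection $D^\pm$ is close to a flat connection $D_0$, for which $\xi_\pm$ is parallel. After a gauge transformation \cite[\S2.3]{DK} we have $D^\pm=D_0+a$, with $d_{D_0}^*a=0$ and $a$ small in $C^0$. As $\pi_1(N)$ is finite, the first cohomology of $N$ with flat real coefficients vanishes. Hence
\[
\|a\|_2\le C\|d_{D_0}a\|_2\le C\|\Omega\|_2+C\|a\|_\infty\|a\|_2 ,
\]
and $\|a\|_2^2\le C\de$ by \eqref{curv}. So Proposition \ref{transport} gives sections $\psi_\pm$ over $M$ with $|\psi_\pm|\le1$ and
\begin{equation}\label{psi}
\int_M\bigl(|D^\pm\psi_\pm|^2+1-|\psi_\pm|^2\bigr)Z\le C\de .
\end{equation}
The rank exceeds the dimension. So after a small perturbation and rescaling we may assume that $\psi_\pm$ have no zeros.

{\it Step 2: the metric.} Put $\hat\psi_\pm=\psi_\pm/|\psi_\pm|$, and
\[
w=\sqrt Z\,|\psi_+||\psi_-|,\qquad\tilde g=w^4g .
\]
Then $w\le\sqrt Z$. From \eqref{c2}, \eqref{psi} and $Z^2\le2+2(Z-1)^2$ we get
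\begin{equation}\label{w}
\int_M\Bigl(|\na w|^2+w^2(w^2-1)^2+(Z^3-w^6)+w^2|D^\pm\hat\psi_\pm|^2\Bigr)\,dV_g\le C\de .
\end{equation}
With \eqref{c1} this gives $\vol(\tilde g)=V+O(\de)$. As $R>0$, it also gives
\[
E_g(w)\le C\de+\int RZ\le6V+C\de .
\]
Since $Q(\tilde g)\ge Y(c)$, we conclude that $Q(\tilde g)=Y_N+O(\de)$.

Identify the spinor bundles of $g$ and $\tilde g$, and let $\tilde D^\pm_X=\tilde\na_X\pm\frac12X\,\tilde\cdot\,$. Then $|\tilde D^\pm-D^\pm|_g\le C(|\na w|/w+|w^2-1|)$. For $1$-forms, $|\cdot|_{\tilde g}^2\,dV_{\tilde g}=w^2|\cdot|_g^2\,dV_g$. So \eqref{w} implies
\begin{equation}\label{killing}
\int_M|\tilde D^\pm\hat\psi_\pm|^2\,dV_{\tilde g}\le C\de .
\end{equation}

{\it Step 3: the map.} Work on the covering of $(M,\tilde g)$. Using the quaternion-valued Hermitian product, define
\[
F=\langle\hat\psi_+,\hat\psi_-\rangle\in Sp(1),\qquad
\Phi(X)=\langle\hat\psi_+,X\cdot\hat\psi_-\rangle\in T_FSp(1).
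\]
Then $\Phi$ is a linear isometry at each point. Put $\omega=|\tilde D^+\hat\psi_+|+|\tilde D^-\hat\psi_-|$. For unit vectors $X,Y$, differentiation gives
\[
dF(X)=\Phi(X)+O(\omega),\qquad(\na_Y\Phi)(X)=-\tilde g(X,Y)F+O(\omega),
\]
where the second derivative is taken in $\mathbb H$. The term $-\tilde g(X,Y)F$ is normal to $Sp(1)$.

Also $F(\gamma x)=\rho_+(\gamma)F(x)\rho_-(\gamma)^{-1}$. The same formulas applied to $\xi_\pm$ give an isometry $\Sph^3\to Sp(1)$ with the same equivariance. So the quotient of $Sp(1)$ by this action is $(N,g_N)$. Thus $F$ and $\Phi$ descend to $M$, the resulting map $f$ is onto on $\pi_1$, and \eqref{killing} is the required estimate.
\end{proof}

\subsection{The exponent is optimal}

\begin{prop}\label{optimal}
There are conformal classes $c_s$ on $N$, with deficits $\de_s=Y_N-Y(c_s)$ positive and tending to zero, with the following property. If $\tilde g\in c_s$ has $|\vol(\tilde g)-V|+|Q(\tilde g)-Y_N|=O(\de_s)$, then for some fixed $b>0$, all small $s$ and all $(f,\Phi)$,
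\[
\mathcal D:=\int\bigl(|df-\Phi|^2+|\na\Phi|^2\bigr)\,dV_{\tilde g}\ge b\,\de_s .
\]
\end{prop}

\begin{proof}
Let $c_s=[g_N+s\sigma]$, where $\sigma\ne0$ is trace-free and divergence-free. The round metric is a unique and nondegenerate minimizer in its class, and $Y_N<Y_{\Sph}$ excludes concentration. So for small $s>0$ the Yamabe metric $g_s\in c_s$ of volume $V$ is unique, smooth in $s$, and uniformly nondegenerate. The second variation formula shows that $\de_s$ is comparable to $s^2$. Hence $\tilde g=w^4g_s$ with $\|w-1\|_{H^1}=O(s)$.

The trace-free Ricci tensor of $g_s$ is $s\sigma_s$, where $\sigma_s$ is divergence-free and tends to $\sigma_0=\frac12(\na^*\na+2)\sigma\ne0$. Choose a cut-off $\chi$ supported in $[\frac12,2]$ and equal to $1$ near $1$. Using $g_s$ for the integral, put
\[
J=\int\chi(w)\,\bigl\langle\mathring{\Ric}(\tilde g),\sigma_s\bigr\rangle .
\]
We have $\mathring{\Ric}(\tilde g)=s\sigma_s-2\mathring\na^2w/w+O(|\na w|^2/w^2)$. Up to $O(|\na w|^2)$, the tensor $\chi(w)\na^2w/w$ is a Hessian, and Hessians are orthogonal to $\sigma_s$. So $J=s\|\sigma_0\|_2^2+o(s)$.

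On the other hand, pull back the connection of $N$ by $\Phi$. The result is $\tilde\na+a$ with $|a|=|\na\Phi|$, and its curvature is that of constant curvature $1$, evaluated on $\Phi^{-1}df$. Therefore
\[
\mathring{\Ric}(\tilde g)=\tilde\na a*1+O\bigl(|a|^2+|df-\Phi|+|df-\Phi|^2\bigr).
\]
Integrating by parts, and using that $w$ is bounded in $H^1$, we get $|J|\le C_\sigma(\sqrt{\mathcal D}+\mathcal D)$. So $\mathcal D$ is at least a fixed multiple of $s^2$.
\end{proof}

\section{Constant scalar curvature metrics}\label{s4}

In this section $M=N_1\#\cdots\#N_k\#M'$, where $N_i=\Sph^3/\Gamma_i$ and $|\Gamma_i|=q\ge3$ for all $i$. The numbers $V$ and $Y_N$ are the same for each $N_i$. We consider a sequence of conformal classes $c_j$ with $Y(c_j)\to Y_N$, and we allow $M'$ to vary with $j$. Usually we drop the index $j$, and $o(1)$ refers to $j\to\infty$.

Let $X$ be the space of $H^1$ conformal factors. Each $g\in c$ identifies $X$ with $H^1(M,g)$, and the quantities $E(\zeta)$, $\|\zeta\|_6$ and $\int\phi^4\zeta^2$ do not depend on $g$. We give $X$ the Hilbert norm $E^{1/2}$. The Sobolev inequality $Y(c)\|\zeta\|_6^2\le E(\zeta)$ is then uniform in $j$.

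Applying Proposition \ref{choice} to $N_i$ gives a metric $g_i$ and a function $Z_i$. Let $\phi_i\in X$ be the element represented by $\sqrt{Z_i}$ in the metric $g_i$. By \eqref{c1} and \eqref{c2},
\begin{equation}\label{phi}
E(\phi_i)\to6V,\qquad\int\phi_i^6\to V .
\end{equation}
In the metric $g_i$, with $Z=Z_i$, we also have
\begin{equation}\label{small}
\|\na\sqrt Z\|_2+\|R-6Z^2\|_{3/2}+\|Z^3-Z\|_1+\|RZ-6Z\|_1\to0 .
\end{equation}
For the second term, \eqref{c1} says that H\"older's inequality is almost an equality for both $\int RZ$ and $\int6Z^2\cdot Z$, so uniform convexity of $L^{3/2}$ applies. The other terms follow from this and \eqref{c2}.

\subsection{The spectrum of one summand}

Fix $i$, and write $N=N_i$, $g=g_i$ and $Z=Z_i$. The next lemma replaces Rellich's theorem. Its use of the heat flow follows the proof of the Poincar\'e inequality by Hein and Naber \cite{HN}.

\begin{lem}\label{rellich}
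Let $v_j:M\to\R^d$ be Lipschitz, with $\int(|\na v_j|^2+|v_j|^2)Z$ bounded. Then along a subsequence there is $v\in H^1(N,\R^d)$ with
\[
\int_N|\na v|^2\le\liminf\int_M|\na v_j|^2Z,\qquad\int_M\Theta(v_j)Z\to\int_N\Theta(v)
\]
for every smooth $\Theta$ with bounded second derivatives. The same holds, with $\Theta(v)=|v|^2$, for sections of the flat bundle defined by an orthogonal representation of $\Gamma_i$.
\end{lem}

\begin{proof}
We may assume $v_j$ is smooth. Extend it to a bounded solution of $\Box v=0$, by Lemma \ref{linear}. Then $\Box|\na v|^2=-2|\na^2v|^2$. By \eqref{parts2}, the energy $\int|\na v|^2H$ is nonincreasing, and
\[
\Bigl|\frac d{dt}\int\Theta(v)H\Bigr|\le C_\Theta\int|\na v|^2H .
\]
By Lemma \ref{round} there are times $t_j\to0$ at which $N_{t_j}$ converges smoothly to $N$, and $VH\to1$. Apply Rellich's theorem to $v_j(t_j)$.
\end{proof}

For $\phi\in X$ define a compact nonnegative operator $A_\phi$ on $X$ by
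\[
E(A_\phi\zeta,\xi)=\int\phi^4\zeta\xi .
\]
Let $\mu_1(\phi)\le\mu_2(\phi)\le\cdots$ be the reciprocals of its eigenvalues. For smooth positive $\phi$ these are the eigenvalues of $-8\Delta+R$ in the metric defined by $\phi$. The Sobolev inequality gives
\begin{equation}\label{lip}
\|A_\phi-A_{\phi'}\|\le C\|\phi^4-\phi'^4\|_{3/2}.
\end{equation}

\begin{prop}\label{spec}
For each $l$, the number $\mu_l(\phi_i)$ converges to the $l$-th eigenvalue $\mu_l^N$ of $-8\Delta+6$ on $N_i$.
\end{prop}

\begin{proof}
Take $w,f,\Phi$ from the proof of Theorem \ref{main}, and let $\chi$ be smooth on $N$. The vector field $\Phi^{-1}(\na\chi\circ f)$ has $\tilde g$-divergence $\Delta\chi\circ f+O(|df-\Phi|+|\na\Phi|)$. So $\int\Delta\chi\circ f\,dV_{\tilde g}\to0$. As $\vol(\tilde g)\to V$, it follows that $f_*dV_{\tilde g}$ converges weakly to $dV_{g_N}$.

By \eqref{w} we have $\|w-\sqrt Z\|_6\to0$ and $\|\na w\|_2\to0$. With \eqref{small} and Theorem \ref{main}, this shows that $\zeta=w\cdot(\chi\circ f)$ satisfies
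\[
E_g(\zeta)\to\int_N\bigl(8|\na\chi|^2+6\chi^2\bigr),\qquad\int Z^2\zeta^2\to\int_N\chi^2 .
\]
The minimax principle gives $\limsup\mu_l(\phi_i)\le\mu_l^N$.

Conversely, let $\zeta_1,\dots,\zeta_l$ be the first eigenfunctions, with $\int Z^2\zeta_a\zeta_b=\de_{ab}$. They are bounded in $X$, and hence in $L^6$. Let $v_a$ be $\zeta_a/\sqrt Z$ truncated at the levels $\pm K$. Then $\sqrt Z|\na v_a|\le|\na\zeta_a|+K|\na\sqrt Z|$ and $RZv_a^2\le R\zeta_a^2$. So by \eqref{small},
\[
\mu_a(\phi_i)\ge\int\bigl(8|\na v_a|^2+6v_a^2\bigr)Z-o(1).
\]
Wherever $v_a$ or $v_b$ is truncated, $Z^2|\zeta_a\zeta_b|\le K^{-4}(\zeta_a^6+\zeta_b^6)$. Thus $\int v_av_bZ$ differs from $\de_{ab}$ by at most $C_lK^{-4}+o(1)$. Apply Lemma \ref{rellich}, and then the variational principle for sums of eigenvalues on $N$. Letting $K\to\infty$ gives
\[
\liminf\sum_{a\le l}\mu_a(\phi_i)\ge\sum_{a\le l}\mu_a^N .
\]
With the upper bounds, this proves the proposition.
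\end{proof}

\subsection{Different summands lie apart}

\begin{prop}\label{apart}
If $i\ne i'$ then $\|\phi_i\phi_{i'}\|_3\to0$.
\end{prop}

\begin{proof}
Work in the metric $g_i$, and write $\phi_{i'}=v\sqrt Z$. Along a subsequence, the distributions of $v$ with respect to $Z^3dV$ converge to a measure $\nu$ on $[0,\infty)$. By \eqref{phi}, $\int x^6d\nu=mV$ for some $m\in[0,1]$. If $m=0$ then $\int v^3Z^3\to0$, which is the claim. So suppose $m>0$.

For fixed $K$ the function $x^6-(x-K)_+^6$ grows like $x^5$, so its integrals converge. We may therefore choose $K=K_j\to\infty$ so slowly that $\int(v-K)_+^6Z^3\to(1-m)V$, and that $K^2$ times \eqref{small} tends to zero. Put
\[
v'=\min(v,K),\qquad\zeta=(v-K)_+\sqrt Z,\qquad\text{so that}\quad\phi_{i'}=v'\sqrt Z+\zeta .
\]
Since $v'=K$ where $\zeta>0$, and $R>0$, the cross term $E(v'\sqrt Z,\zeta)$ is at least $-o(1)$. Applying the Sobolev inequality to $\zeta$, we get
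\begin{equation}\label{split}
6V\ge\limsup\int\bigl(8|\na v'|^2+6v'^2\bigr)Z+6V(1-m)^{1/3}.
\end{equation}
By Lemma \ref{rellich}, the functions $v'$ have a limit $v_\infty\in H^1(N_i)$ with distribution $\nu$. The first term on the right of \eqref{split} is at least $E_{g_N}(v_\infty)\ge6Vm^{1/3}$. So $m=1$, and $v_\infty$ is a Yamabe minimizer. By Obata's theorem $v_\infty=1$, and then \eqref{split} gives $\int|\na v'|^2Z\to0$.

Take a nonzero orthogonal representation of $\Gamma_i$ without invariant vectors, and form the flat bundle on $M$. Extend it over the flow of $g_{i'}$. It is trivial on the round end belonging to $N_{i'}$, so Proposition \ref{transport} applies with $\psi_*$ parallel. This gives a section $\psi$ over $M$ with $|\psi|\le1$ and
\[
\int|\na\psi|^2\phi_{i'}^2\to0,\qquad\int(1-|\psi|^2)\phi_{i'}^6\to0 .
\]
Both integrals are conformally invariant. Hence $\psi'=\min(v,1)\psi$ satisfies, in the metric $g_i$,
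\[
\int|\na\psi'|^2Z\to0,\qquad\int|\psi'|^2Z\to V .
\]
Lemma \ref{rellich} now produces a nonzero parallel section over $N_i$. This contradicts the choice of representation.
\end{proof}

\subsection{Existence of the metrics}

We now have approximate solutions, a uniform Sobolev inequality and control of the spectrum. These are the three inputs of Joyce's perturbation argument \cite[\S3]{Joy}, which he obtains from an explicit neck, and we finish in the same way.

\begin{thm}\label{multi}
Let $M=N_1\#\cdots\#N_k\#M'$, where $M'$ is closed and oriented and the $N_i$ are spherical space forms with fundamental groups of order $q\ge3$. Let $c_j$ be conformal classes on $M$ with $Y(c_j)\to6(2\pi^2/q)^{2/3}$. Then for large $j$ the class $c_j$ contains $2^k-1$ distinct metrics $g_{j,I}$ of scalar curvature $6$, indexed by the nonempty sets $I\subset\{1,\dots,k\}$. As $j\to\infty$, the volume and each Laplace eigenvalue of $g_{j,I}$ converge to those of the disjoint union of the round manifolds $N_i$, $i\in I$.
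\end{thm}

\begin{proof}
Let $L:X\to X^*$ be the conformal Laplacian. Its inverse preserves positivity. We look for zeros of
\[
G(\phi)=\phi-6L^{-1}(\phi_+^5),\qquad\text{whose derivative is}\quad DG(\phi)=1-30A_{\phi_+}.
\]
By the Sobolev inequality and \eqref{phi},
\[
E\bigl(G(\phi_i)\bigr)\le E(\phi_i)-12\|\phi_i\|_6^6+36\,Y(c)^{-1}\|\phi_i\|_6^{10}\longrightarrow6V-12V+6V=0 .
\]
Put $\phi_I=\sum_{i\in I}\phi_i$ and $A_i=A_{\phi_i}$. Proposition \ref{apart} and H\"older's inequality show that
\[
G(\phi_I)\to0,\qquad\Bigl\|A_{\phi_I}-\sum_{i\in I}A_i\Bigr\|\to0,\qquad\int\phi_I^6\to|I|V .
\]

We claim that $\|A_iA_{i'}\|\to0$ for $i\ne i'$. Let $E(\xi)\le1$ and $K>0$. Since $\phi_{i'}^4|\xi|\le K\phi_{i'}^5+K^{-4}|\xi|^5$ and $G(\phi_{i'})\to0$, we have
\[
|A_{i'}\xi|\le\tfrac16K\phi_{i'}+r,\qquad\|r\|_6\le CK^{-4}+o(1),
\]
uniformly in $\xi$. Therefore
\[
E(A_iA_{i'}\xi)^{1/2}\le C\|\phi_i^4A_{i'}\xi\|_{6/5}\le CK\|\phi_i\phi_{i'}\|_3+CK^{-4}+o(1),
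\]
and the claim follows.

The nonzero eigenvalues of $\sum A_i$ are those of the block operator $(A_i^{1/2}A_{i'}^{1/2})$ on $X^{|I|}$. Its off-diagonal blocks tend to zero, by the claim. So by Proposition \ref{spec}, each $\mu_l(\phi_I)$ converges to the $l$-th eigenvalue of $-8\Delta+6$ on $\coprod_{i\in I}N_i$. These eigenvalues are either $6$ or at least $70$. Hence $DG(\phi_I)$ has a uniformly bounded inverse. By \eqref{lip}, $DG$ is uniformly Lipschitz on bounded sets.

The contraction mapping principle now gives a zero $\bar\phi_I$ of $G$ with $E(\bar\phi_I-\phi_I)\to0$. It is nonnegative and nonzero. It is smooth and positive by Trudinger's theorem \cite{Tru} and the maximum principle. So it defines a metric $g_{j,I}\in c_j$ of scalar curvature $6$. The volumes converge because $\|\bar\phi_I-\phi_I\|_6\to0$, and the eigenvalues by \eqref{lip}. Finally, Proposition \ref{apart} keeps the $\phi_I$ a definite distance apart in $L^6$, so the metrics are distinct.
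\end{proof}

Suppose $M$ admits positive scalar curvature, and the largest order of a spherical summand is $q\ge3$. Kobayashi's inequality \cite{Kob} and Proposition \ref{choice} show that $Y_N$ is the supremum of $Y(c)$ on $M$. So Theorems \ref{main} and \ref{multi} apply to every maximizing sequence on such a manifold.

\appendix
\section{Appendix. Heat equations on a singular Ricci flow}

Here we prove Proposition \ref{heat}, and justify the integrations used in \S\ref{s3} and \S\ref{s4}. Heat kernels on singular Ricci flows were constructed by Lai \cite[\S5]{Lai}, who proves that they decay faster than any power of $R$. We need only the first power, but with a constant that is uniform in $g$, so we give a direct argument.

\subsection{Existence and decay}

\begin{lem}\label{barrier}
We have $\Box^*(1/R)>0$ wherever $R\ge R_0$, with $R_0$ uniform for $g$ in a compact set.
\end{lem}

\begin{proof}
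Using $\partial_tR=\Delta R+2|\Ric|^2$, we find
\[
R^2\,\Box^*(1/R)=2\Bigl(\partial_tR-\frac{|\na R|^2}R\Bigr)+\bigl(R^2-2|\Ric|^2\bigr).
\]
Consider this on a $\kappa$-solution, where $0\le\Ric\le\frac12Rg$. The first bracket is nonnegative by Hamilton's trace Harnack inequality \cite{Ham2}, applied with the vector $-\na R/R$. The second equals $4\sum_{a<b}K_aK_b$, where $K_a\ge0$ are the principal sectional curvatures. If it vanishes somewhere, then the solution is a quotient of the shrinking cylinder, and the first bracket equals $R^2$.

So the sum is positive. It is at least a fixed multiple of $R^2$, because $\kappa$-solutions other than round quotients form a compact family up to scaling \cite[\S1]{Per2}, and round quotients are checked directly. Now apply Theorem \ref{srf}(ii).
\end{proof}

Exhaust $\M_{[0,t_1]}$ by compact regions, each a finite stack of product domains over consecutive time intervals. On such a region a linear parabolic equation can be solved one interval at a time, with zero lateral data, extending by zero between intervals.

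Do this for $\Box^*H=0$, with the final data of Proposition \ref{heat}. Let $H_0=1/\vol(N_{t_1})$, and increase $R_0$ so that $R_0\ge\max_{N_{t_1}}R$. As $R>0$, the maximum principle gives $0\le H\le H_0$. Lemma \ref{barrier} then gives
\begin{equation}\label{decay}
H\le H_0R_0/R .
\end{equation}
Interior estimates provide a smooth limit on $\M_{[0,t_1]}$ satisfying \eqref{decay}.

Since $R$ is proper, a solution with $RH$ bounded tends to zero at infinity. So it is unique, by the maximum principle. It is positive on $M$ by the strong maximum principle and Theorem \ref{srf}(iv). Now let $g_i\to g$. The bound \eqref{decay} is uniform. By Theorem \ref{srf}(iii) and Lemma \ref{end}, every subsequence of the solutions for $g_i$ subconverges smoothly to a solution for $g$. Uniqueness gives the continuity asserted in Proposition \ref{heat}.

The same exhaustion, with Kato's inequality, proves the following.

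\begin{lem}\label{linear}
Let $D$ be a metric connection on a Euclidean bundle over $\M$.

{\rm(a)} Smooth data $\Psi$ on $N_{t_*}$ with $|\Psi|\le H$, extended by zero to $\M_{t_*}$, extend to a solution of $-D_t\Psi=\Delta\Psi-R\Psi$ on $\M_{[0,t_*]}$ with $|\Psi|\le H$.

{\rm(b)} Smooth data on $M$ extend to a bounded solution of $D_tv=\Delta v$.
\end{lem}

By Theorem \ref{srf}(ii) and interior estimates, $|\na^lH|\le C_gR^{l/2-1}$ for $l\le2$. For a flat bundle in (b), similarly $|\na^lv|\le C_{g,v}R^{l/2}$. A nonnegative function $p$ on a ball of radius $r$ and bounded geometry satisfies, at the centre,
\begin{equation}\label{glaeser}
|\na p|^2\le Cp\,\bigl(r^{-2}\sup p+\sup|\na^2p|\bigr),
\end{equation}
by Taylor's theorem. Hence $|\na H|^2\le C_gH$.

\subsection{Integration by parts}\label{A2}

Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\eta=\chi(R/K)$. It has compact support, and $|\na\eta|^2+|\Box\eta|\le C_gR$, with these derivatives supported in $\{R\ge K\}$. Since $R$ is integrable, \eqref{decay} gives
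\begin{equation}\label{tail}
\iint_{R\ge K}\bigl(R+R^2H\bigr)\longrightarrow0\qquad\text{as }K\to\infty .
\end{equation}
For smooth $p$ we have
\begin{equation}\label{local}
\frac d{dt}\int\eta p=\int\bigl(p\,\Box\eta-\eta\,\Box^*p\bigr).
\end{equation}

We apply \eqref{local} also to the functions
\[
H\log H,\qquad(2\Delta h-|\na h|^2+R)H,\qquad|\psi|^2H,\qquad|D\psi|^2H,
\]
set equal to zero where $H=0$. To justify this, cover the support of $\eta$ by finitely many product cylinders with connected base. By the strong maximum principle, in each cylinder $H$ is positive before some time $s$ and zero from then on. As $t\uparrow s$, the functions $H$ and $\Psi$ tend to zero with all their derivatives. Apply \eqref{glaeser} to $H$ and to $H+\langle\Psi,\xi\rangle$, for local unit sections $\xi$. This gives $|\na H|^2+|D\Psi|^2=o(H)$. So all four functions tend to zero as $t\uparrow s$. Thus $\int\eta p$ is continuous in $t$, and satisfies \eqref{local} except at finitely many times. The same holds with $\eta^4$ in place of $\eta$.

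Letting $K\to\infty$ and using \eqref{tail}, we obtain two rules, valid in integrated form. If $p$ is bounded, and $\Box^*p$ has one sign, then
\begin{equation}\label{parts}
\frac d{dt}\int p=-\int\Box^*p .
\end{equation}
If $|p|\le C_gR$ and $|\na p|\le C_gR^{3/2}$, and $H\,\Box p$ is integrable or has one sign, then
\begin{equation}\label{parts2}
\frac d{dt}\int pH=\int H\,\Box p .
\end{equation}
The second rule comes from $\frac d{dt}\int\eta pH=\int H\,\Box(\eta p)$.

We can now finish the proof of Proposition \ref{heat}. Taking $p=1$ and $p=R$ in \eqref{parts2} gives $\int H=1$ and the formula for $\Sc'$. On each slice $H\Delta\eta$ is bounded and supported in $\{R\ge K\}$, whose volume tends to zero. So $\int\Delta H=0$, that is, $\int\Delta h\,H=\int|\na h|^2H$. Finally, we have
\begin{gather*}
\Box^*(H\log H)=-(R+|\na h|^2)H,\\
\Box^*\bigl((2\Delta h-|\na h|^2+R)H\bigr)=-2|\Ric+\na^2h|^2H,
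\end{gather*}
the second being Perelman's identity \cite{Per1}. Both functions on the left are bounded, by \eqref{decay} and the derivative estimates above. So \eqref{parts} gives the formulas for $\Ent'$ and $\F'$. \qed

\end{document}
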